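# The ECH Weyl law from linking numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a new proof that the spectral invariants of embedded contact homology (ECH) recover the volume of every closed contact three-manifold. Earlier proofs of the upper bound estimate solutions of the Seiberg–Witten equations. We replace that analysis by a computation of linking numbers in an open book.

## 1. Introduction

Let $Y$ be a closed connected three-manifold with a contact form $\lambda$, possibly degenerate. Put $\xi=\ker\lambda$ and $\operatorname{vol}(\lambda)=\int_Y\lambda\wedge d\lambda$. Call $\Gamma\in H_1(Y)$ *admissible* if $c_1(\xi)+2\operatorname{PD}(\Gamma)$ is torsion. For each admissible $\Gamma$, fix an absolute $\mathbb Z$-grading $I$ on $ECH(Y,\xi,\Gamma)$, with $\mathbb Z/2$ coefficients. Write $c_\sigma(\lambda)$ for the spectral invariant of a nonzero class $\sigma$.

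**Theorem** (Cristofaro-Gardiner–Hutchings–Ramos [CHR, Thm. 1.3]). *Let $\Gamma$ be admissible, and let $\sigma_k\in ECH(Y,\xi,\Gamma)$ be nonzero homogeneous classes with $I(\sigma_k)\to\infty$. Then*
$$\lim_{k\to\infty}\frac{c_{\sigma_k}(\lambda)^2}{I(\sigma_k)}=\operatorname{vol}(\lambda).$$

**Previous proofs.** Hutchings conjectured the theorem and proved special cases, including the tight three-sphere [H1, §8]. In [CHR], the lower bound is proved by ball packing and the upper bound by gauge theory. Sun [Su] and Cristofaro-Gardiner–Savale [CS] proved both bounds by gauge theory, with errors $O(I^{125/252})$ and $O(I^{2/5})$ in $c_\sigma$, respectively. I know of no other proof of the general case. For general $Y$, the Weyl law for elementary spectral invariants is itself obtained by comparison with ECH; see [H4] and [Sh, §1.4].

All three proofs follow a min-max family of solutions to the perturbed Seiberg–Witten equations, as in [T1]. They need a priori estimates for the solutions, a spectral flow or eta invariant estimate, a differential inequality along the family, and an identification of the limiting energy with $c_\sigma$.

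**What is new.** We prove the full theorem without any of these four ingredients. Seiberg–Witten theory remains in the foundations of ECH, but we use it only through the formal properties listed in §2. We obtain no error term.

The proof concerns the *defect*
$$D(\lambda)=\limsup_{I(\sigma)\to\infty}\frac{c_\sigma(\lambda)^2}{I(\sigma)}-\operatorname{vol}(\lambda).$$

1. Packing shows that $D\ge0$ and that $D$ is monotone under suitable cobordisms (§3). We may therefore add many positive boundary twists to a supporting open book (§5).
2. The ECH index is a self-linking number, up to an error linear in the action (§4). On the twisted open book this gives $D(\lambda_T)=O(T)$ for explicit contact forms $\lambda_T$ of size $T$ (§6).
3. The defect scales quadratically with the size of the form. So it is zero.

**Credit.** The packing argument of §3 adapts [H1, §8] and [CHR, §3]; compare also [EH]. We prove the version we need. Viewing the index as a helicity in the sense of Arnold [A] is suggested by [H3] and [CHHL]. The configuration space method in §4 is classical; see [BTa]. The new steps are the reduction to a twisted open book, the identity (10), and the scaling argument.

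## 2. Standard facts

Three-manifolds are closed, oriented and, unless stated otherwise, connected. An *orbit set* is a finite sum $\alpha=\sum m_j\gamma_j$ of distinct simple Reeb orbits with nonnegative integer coefficients. Its action is $\mathcal A(\alpha)=\int_\alpha\lambda$.

For nondegenerate $\lambda$, the group $ECH(Y)=\bigoplus_\Gamma ECH(Y,\xi,\Gamma)$ is the homology of a complex generated by certain orbit sets. The number $c_\sigma(\lambda)\ge 0$ is the least $L$ such that $\sigma$ is represented by a sum of generators of action at most $L$. The complex splits by $\Gamma$ and by degree, so $c_\sigma$ is the largest spectral invariant of a component of $\sigma$. For a positive function $f$,
$$(\min f)\,c_\sigma(\lambda)\le c_\sigma(f\lambda)\le(\max f)\,c_\sigma(\lambda),\tag{1}$$
and $c_\sigma$ extends to degenerate forms by continuity [H1].

The admissible classes form a finite nonempty set. From now on, *homogeneous* means nonzero and contained in one degree of one admissible $\Gamma$.

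We quote six facts. The first three are also the inputs to the lower bound in [CHR].

**(F1) Large degrees** [T2; KM, §§22, 35]. There is an isomorphism $ECH_*(Y,\xi,\Gamma)\cong\widehat{HM}^{-*}(Y,\mathfrak s_\xi+\operatorname{PD}\Gamma)$ respecting the $U$ maps. Admissible classes correspond to torsion spin-c structures. The group $\overline{HM}(Y,\mathfrak s)$ is nonzero exactly when $\mathfrak s$ is torsion. It is finite-dimensional in each degree, and $U$ is invertible on it. For torsion $\mathfrak s$, the natural map $\widehat{HM}_j\to\overline{HM}_{j-1}$ is an isomorphism for $j\ll0$. In particular, for admissible $\Gamma$, the map $U:ECH_{j+2}\to ECH_j$ is an isomorphism for $j\gg0$.

**(F2) Cobordism maps** [HT, Thm. 1.9 and the remarks after it; H1, Thm. 2.3 and its proof]. An *exact cobordism* from $(Y_+,\lambda_+)$ to $(Y_-,\lambda_-)$ is a compact symplectic manifold $(W,\omega)$ with boundary $Y_+-Y_-$, such that some primitive of $\omega$ restricts to $\lambda_\pm$. The ends may be disconnected or empty.

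If $\lambda_\pm$ are nondegenerate, $W$ induces a map $\Phi_W:ECH(Y_+)\to ECH(Y_-)$ which does not increase spectral invariants. These maps respect composition and take disjoint unions to tensor products. They intertwine the $U$ maps of any positive and negative boundary components in the same component of $W$. If $W$ and $Y_\pm$ are connected, $\Phi_W$ is the map induced on $\widehat{HM}^*$. (The restriction to $\Gamma=0$ in [H1] is needed only for weakly exact cobordisms, which we do not use.)

**(F3) Ellipsoids** [H2, §§3.7, 4.1]. If $a/b$ is irrational, the complex of $\partial E(a,b)$ has zero differential. Its generators $\zeta_0,\zeta_1,\dots$ satisfy $U\zeta_{m+1}=\zeta_m$ and $U\zeta_0=0$. Their actions are the numbers $pa+qb$, with $p,q\in\mathbb Z_{\ge0}$, in increasing order. Counting lattice points in a triangle gives
$$\mathcal A(\zeta_m)\ge\sqrt{2ab(m+1)}-a-b.\tag{2}$$

**(F4) The index** [H2, §3; CHHL, §2]. Let $\alpha=\sum m_j\gamma_j$ and $\alpha'=\sum m_j'\gamma_j$ be orbit sets in the same admissible class. Choose a 2-chain $Z$ with $\partial Z=\alpha-\alpha'$ and a trivialization $\tau$ of $\xi$ over the orbits. Let $\rho_\tau(\gamma)$ be the rotation number of the linearized flow along $\gamma$. The relative grading is
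$$I(\alpha,\alpha')=c_1(Z,\tau)+Q_\tau(Z)+CZ_\tau(\alpha)-CZ_\tau(\alpha'),$$
where $c_1(Z,\tau)$ is the relative Chern number of $\xi$, and
$$CZ_\tau(\alpha)=\sum_j\sum_{k=1}^{m_j}\big(\lfloor k\rho_\tau(\gamma_j)\rfloor+\lceil k\rho_\tau(\gamma_j)\rceil\big).$$
The term $Q_\tau(Z)$ is the intersection number of two lifts of $Z$ to $[-1,1]\times Y$. One has boundary $\{1\}\times\alpha-\{-1\}\times\alpha'$, and the other has this boundary pushed off along $\tau$. Build the lifts from vertical cylinders and copies of $Z$ at two different heights. Denoting push-offs by a superscript $\tau$, we get
$$Q_\tau(Z)=Z\cdot(\alpha+\alpha')^\tau.\tag{3}$$

These formulas make sense for degenerate $\lambda$. Suppose $f_\nu\to1$ in $C^2$, and orbit sets $\alpha_\nu,\alpha'_\nu$ of $f_\nu\lambda$ converge as currents to $\alpha,\alpha'$. Then, for large $\nu$,
$$|I(\alpha_\nu,\alpha'_\nu)-I(\alpha,\alpha')|\le2\sum_j(m_j+m_j').\tag{4}$$
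This is [CHHL, Prop. 3.1], a local statement about flows near periodic orbits which involves no Floer theory.

**(F5) Surgery** [KMOS, Thm. 2.4 and §2.6]. For a knot in $Y$ with framing $p$, let $Y_p$ be the result of surgery and $W_p$ its trace. The sequence
$$\overline{HM}_\bullet(Y_p)\longrightarrow\overline{HM}_\bullet(Y)\longrightarrow\overline{HM}_\bullet(Y_{p-1})$$
induced by $-W_p$ and $W_{p-1}$ is exact. A cobordism with $b^+>0$ induces zero on $\overline{HM}_\bullet$. Here the bullet denotes completion in negative degrees, and maps are summed over spin-c structures.

**(F6) Open books** [Gi; Et]. Every contact structure is supported by an open book with connected binding. The open book determines the contact manifold, and positive stabilization does not change it. Adding a right-handed Dehn twist along a Legendrian curve in a page is Legendrian surgery. Its trace, with framing one less than the page framing, is an exact cobordism from the new contact manifold to the old one, for suitable contact forms.

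## 3. Packing

**Lemma 1.** *Let $W$ be a connected exact cobordism between connected manifolds with nondegenerate forms $\lambda_\pm$. Let $0<v<\operatorname{vol}(\lambda_+)-\operatorname{vol}(\lambda_-)$. There is a constant $C$ such that, whenever $U^k\Phi_W\sigma\neq0$,*
$$c_\sigma(\lambda_+)\ge c_{U^k\Phi_W\sigma}(\lambda_-)+\sqrt{2kv}-C.$$

*Proof.* By Stokes's theorem, $\int_W\omega^2>v$. By the theorems of Darboux and Vitali, the interior of $W$ contains disjoint irrational ellipsoids $E_i=E(a_i,b_i)$, $1\le i\le l$, with $v':=\sum a_ib_i\ge v$. Add an exact form supported near the $E_i$ to make the primitive of $\omega$ standard on them. Their complement $W'$ is then a connected exact cobordism.

Choose nonnegative integers $k_i$ with $\sum k_i=k$ and $k_i+1\ge ka_ib_i/v'$. By (F2),
$$U^k\Phi_W=(1\otimes\Phi_{E_1}U^{k_1}\otimes\dots\otimes\Phi_{E_l}U^{k_l})\,\Phi_{W'}.$$
Write $\Phi_{W'}\sigma=\sum_m\sigma_m\otimes\zeta_{m_1}\otimes\dots\otimes\zeta_{m_l}$. Then $U^k\Phi_W\sigma$ is a sum of classes $\sigma_m$ with $m_i\ge k_i$ for all $i$. One of these is nonzero and satisfies $c_{\sigma_m}\ge c_{U^k\Phi_W\sigma}$. Since the ellipsoid complexes have zero differential,
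$$c_\sigma(\lambda_+)\ge c_{\Phi_{W'}\sigma}\ge c_{\sigma_m}(\lambda_-)+\sum_i\mathcal A(\zeta_{m_i}).$$
By (2), the last sum is at least $\sqrt{2kv'}-\sum(a_i+b_i)$. ∎

**The lower bound.** Let $\lambda$ be nondegenerate and $0<v<\operatorname{vol}(\lambda)$. Apply Lemma 1 to the part of the symplectization between $\varepsilon\lambda$ and $\lambda$, with $\varepsilon$ small. Here $\Phi_W$ is the identity. By (F1), a homogeneous class $\sigma$ of large degree has $U^k\sigma\ne0$ for some $k$ with $2k=I(\sigma)-O(1)$. Letting $v\to\operatorname{vol}(\lambda)$ gives
$$\liminf_{I(\sigma)\to\infty}c_\sigma(\lambda)^2/I(\sigma)\ge\operatorname{vol}(\lambda).\tag{5}$$
By (1), this also holds for degenerate $\lambda$.

Let $V(\lambda)$ be the corresponding upper limit, taken over all homogeneous classes. Then $D(\lambda)=V(\lambda)-\operatorname{vol}(\lambda)$ lies in $[0,\infty]$. It remains to prove that $D=0$.

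**Lemma 2.** *Let $W$ be a connected exact cobordism between connected manifolds. If the induced map $\overline{HM}_\bullet(Y_-)\to\overline{HM}_\bullet(Y_+)$ is injective, then $D(\lambda_-)\le D(\lambda_+)$.*

*Proof.* By (1), we may attach thin collars and assume that $\lambda_\pm$ are nondegenerate. Write $V_\pm=V(\lambda_\pm)$. We may assume $V_+<\infty$.

We claim that every homogeneous $\sigma'\in ECH(Y_-)$ of large degree is a component of some $\Phi_W\sigma_+$, where $\sigma_+$ is a sum of homogeneous classes of degrees $I(\sigma')+O(1)$. Indeed, a graded piece of $\overline{HM}(Y_-)$ is finite-dimensional. It therefore still injects after we project the target onto finitely many graded pieces. Up to powers of the invertible map $U$, the source has only finitely many graded pieces. So the required differences of degree are uniformly bounded. By (F1), the same holds for $\widehat{HM}$ in very negative degrees. Dualizing proves the claim.

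Fix $t>0$, and fix $v$ as in Lemma 1. Given a homogeneous $\sigma\in ECH(Y_-)$ of large degree $j$, put $k=\lfloor tj/2\rfloor$. Write $\sigma=U^k\sigma'$ with $\sigma'$ homogeneous, and take $\sigma_+$ from the claim. Then $\sigma$ is a component of $U^k\Phi_W\sigma_+$, so
$$c_\sigma(\lambda_-)+\sqrt{2kv}-C\le c_{\sigma_+}(\lambda_+).$$
Divide by $\sqrt j$ and take upper limits:
$$\sqrt{V_-}+\sqrt{tv}\le\sqrt{(1+t)V_+}.$$
Thus $V_-$ is finite. The choice $t=v/V_-$ gives $V_-+v\le V_+$. Now let $v\to\operatorname{vol}(\lambda_+)-\operatorname{vol}(\lambda_-)$. ∎

For a constant $r>0$ we have $D(r\lambda)=r^2D(\lambda)$. Applying Lemma 2 to pieces of the symplectization therefore gives
$$D(f\lambda)\ge(\min f)^2D(\lambda).\tag{6}$$
In particular, the condition $D=0$ depends only on the contact structure.

## 4. The index as a self-linking number

Fix any contact form on $Y$. Let $z=\sum m_j\gamma_j$ be a combination of distinct simple orbits, with integer coefficients of either sign. Put $|z|=\sum|m_j|\mathcal A(\gamma_j)$. If $z=\partial Z$ for a real 2-chain $Z$, define its *helicity* by
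$$H(z)=Z\cdot z^\tau+\sum_j m_j^2\rho_\tau(\gamma_j).$$
This is independent of $Z$, because $z^\tau$ bounds. It is also independent of $\tau$: one extra twist along $\gamma_j$ adds $m_j^2$ to the first term and subtracts $1$ from $\rho_\tau(\gamma_j)$. Regarding $\tau$ as a normal framing, we see that $H$ depends only on the oriented flow lines.

**Lemma 3.**

(a) *There is a constant $C$ with $|H(z)|\le C|z|^2$ for all such $z$.*

(b) *Fix an orbit set $\alpha'$ in an admissible class. For orbit sets $\alpha$ homologous to $\alpha'$,*
$$I(\alpha,\alpha')=H(\alpha-\alpha')+O(\mathcal A(\alpha)+1).$$

*Proof. Step 1: a Gauss formula.* Let $M$ be $Y\times Y$ with the diagonal replaced by its normal sphere bundle. This is a compact manifold with boundary. Near the boundary it has coordinates $(x,r,p)$, where $y=x+rp$, $r\ge0$ and $p\in S^2$.

Represent the Poincaré dual of the diagonal by a sum $\kappa$ of products of closed forms on the two factors. A Thom form of the diagonal differs from $\kappa$ by an exact form. It is also the differential of a cut-off angular form, which is smooth on $M$ [BTu, §§11–12]. With suitable orientation conventions, Stokes's theorem therefore gives a smooth 2-form $\Omega$ on $M$ such that
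$$Z\cdot\gamma=\int_{\partial Z\times\gamma}\Omega+\int_Zh_\gamma\tag{7}$$
for every 2-chain $Z$ and every 1-cycle $\gamma$ disjoint from $\partial Z$. Here $h_\gamma$ is obtained by integrating $\kappa$ over $\gamma$. It is a closed 2-form, Poincaré dual to $\gamma$, which depends only on $[\gamma]\in H_1(Y;\mathbb R)$ and is linear in this class.

*Step 2: framings.* Fix a unitary connection on $\xi$. Along each simple orbit, choose a unit section $\tau$ which rotates at constant speed relative to parallel transport, by less than one turn in total. The periods are bounded below, so these sections have uniformly bounded derivative. Hence $\rho_\tau(\gamma)=O(\mathcal A(\gamma))$.

*Step 3: an area bound.* We claim that, for all simple orbits $\gamma,\delta$ and sufficiently small push-offs,
$$\Big|\int_{\gamma\times\delta^\tau}\Omega\Big|\le C\,\mathcal A(\gamma)\mathcal A(\delta).\tag{8}$$
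Since $\Omega$ is bounded, it suffices to bound areas in $M$. Cut the orbits into $O(\mathcal A(\gamma))$ and $O(\mathcal A(\delta))$ short arcs. Any two arcs are either a definite distance apart, or lie in one of finitely many fixed flow boxes.

In a flow box, the arcs are parallel segments $x_0+te$ and $y_0+t'e$. The coordinates $(r,p)$ depend only on $t'-t$. They trace a curve of bounded length, because $r$ is Lipschitz and $p$ moves monotonically along at most half a great circle. (For collinear segments, $p$ is locally constant.) So in all cases the product of two arcs, minus the diagonal, has uniformly bounded area. This proves (8) for $\gamma\ne\delta$.

If $\gamma=\delta$, let the push-off distance $\varepsilon$ tend to zero. The torus $\gamma\times\gamma^\tau$ converges to the off-diagonal part of $\gamma\times\gamma$, together with a strip in $\partial M$. The strip is swept out by the half circles from $-\dot\gamma$ through $\tau$ to $\dot\gamma$, so it has area $O(\mathcal A(\gamma))$ by Step 2. The integrals converge by Stokes's theorem, since the family of tori lifts smoothly to $M$ in polar coordinates on the $(t'-t,\varepsilon)$ half-plane. This proves (8).

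*Step 4: conclusion.* Part (a) follows from (7), (8) and Step 2, since $h_{z^\tau}=0$.

For (b), admissibility lets us choose the connection in Step 2 with Chern form $-2h_{\alpha'}$. Let $z=\alpha-\alpha'=\partial Z$, and write $\approx$ for equality up to $O(\mathcal A(\alpha)+1)$. Note that $\sum(m_j+m_j')\approx0$. By Chern–Weil theory and the choice of $\tau$,
$$c_1(Z,\tau)\approx-2\int_Zh_{\alpha'}.$$
By (3), (7) and (8),
$$Q_\tau(Z)=Z\cdot z^\tau+2Z\cdot(\alpha')^\tau\approx Z\cdot z^\tau+2\int_Zh_{\alpha'}.$$
Finally, the $m'_j$ are fixed, so Step 2 gives
$$CZ_\tau(\alpha)-CZ_\tau(\alpha')\approx\sum_jm_j(m_j+1)\rho_\tau(\gamma_j)\approx\sum_j(m_j-m_j')^2\rho_\tau(\gamma_j).$$
Adding these three relations proves (b). ∎

**Corollary 4.** *For each admissible $\Gamma$ there is an orbit set $\alpha'$ in class $\Gamma$ with the following property. For every homogeneous $\sigma\in ECH(Y,\xi,\Gamma)$, there is an orbit set $\alpha$ in class $\Gamma$ with*
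$$\mathcal A(\alpha)=c_\sigma(\lambda),\qquad I(\sigma)=H(\alpha-\alpha')+O(c_\sigma(\lambda)+1).$$

*Proof.* Take nondegenerate forms $f_\nu\lambda$ converging smoothly to $\lambda$. Each $c_\sigma(f_\nu\lambda)$ is the action of a generator in class $\Gamma$ of degree $I(\sigma)$. These actions are bounded, so a subsequence of the generators converges to an orbit set $\alpha$ of action $c_\sigma(\lambda)$.

Do this first for one fixed homogeneous class $\sigma'$, obtaining $\alpha'$. For any other $\sigma$, pass to a further subsequence. By (4),
$$I(\sigma)-I(\sigma')=I(\alpha,\alpha')+O(\mathcal A(\alpha)+1).$$
Now apply Lemma 3(b). ∎

## 5. Twisting an open book

Choose an open book with connected binding supporting $(Y,\xi)$. Remove a small disc from a boundary collar of the page on which the monodromy is the identity. We obtain a surface $\Sigma$ with two boundary circles, the second of which is new. Its monodromy $\phi$ is the identity near $\partial\Sigma$ and near an arc joining the two circles.

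Let $\theta:N\to\mathbb R/\mathbb Z$ be the mapping torus of $\phi$. On its $i$th boundary torus, let $\ell_i$ be the boundary circle of a fibre, and let $\mu_i=\{\mathrm{pt}\}\times\mathbb R/\mathbb Z$. The arc sweeps out an annulus $S\subset N$, and
$$\partial\Sigma=\ell_1+\ell_2,\qquad\partial S=\mu_1-\mu_2.$$

Let $t_1,t_2$ be the right-handed boundary twists. Denote by $Y_{n_1,n_2}$ the contact manifold supported by $(\Sigma,\phi\,t_1^{n_1}t_2^{n_2})$. It is obtained from $N$ by attaching two solid tori whose meridian discs satisfy
$$\partial\Delta_i=\mu_i-n_i\ell_i.$$
The open book of $Y_{0,1}$ is a positive stabilization of the original one. Thus $Y_{0,1}=(Y,\xi)$.

**Lemma 5.** *If $D=0$ on $Y_{n,n}$ for some $n\ge1$, then $D=0$ on $(Y,\xi)$.*

*Proof.* Suppose $m=n_1+n_2\ge1$. The curve $\ell_1$ is homologically nontrivial in the page, so it can be realized as a Legendrian curve on a page. By (F6), surgery on it gives an exact cobordism $W$ from $Y_{n_1+1,n_2}$ to $Y_{n_1,n_2}$.

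In $Y_{n_1,n_2}$, up to chains in $\partial N$, we have
$$m\ell_1=\partial(S-\Delta_1+\Delta_2+n_2\Sigma).$$
Push $\ell_1$ along the page into the first solid torus. It meets $\Delta_1$ once, positively, and misses the other terms. So the page framing has rational self-linking number $-1/m<0$.

The trace of the page-framed surgery, with its orientation reversed, therefore has $b^+=1$. By (F5), $W$ induces an injection on $\overline{HM}_\bullet$. By Lemma 2, if $D=0$ on $Y_{n_1+1,n_2}$, then $D=0$ on $Y_{n_1,n_2}$.

The same argument applies to $n_2$. Now descend from $(n,n)$ to $(0,1)$. ∎

## 6. The defect of the twisted open book

### The choice of $n$

The Thurston–Winkelnkemper construction (see [Et]) gives a 1-form $\beta$ on $N$ with these properties:

- $d\beta$ is positive on the fibres.
- Near $\partial N\cup S$, the form $\beta$ is pulled back from $\Sigma$.
- In collar coordinates $(s,\varphi,\theta)$ at each boundary torus, $\beta=s\,d\varphi$. Here $\varphi\in\mathbb R/\mathbb Z$, and $s$ increases to $1$ at $\partial N$.
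- For a large constant $K$, the form $K\,d\theta+\beta$ extends to a contact form on $Y_{0,0}$.

Define a vector field $X$ by $\iota_Xd\beta=0$ and $d\theta(X)=1$. It directs the Reeb flow on $N$, and it equals $\partial_\theta$ near $\partial N\cup S$. The *degree* of a cycle $z$ is $\deg z=\int_zd\theta$.

Write $H_0$ for helicity in $Y_{0,0}$. By Lemma 3(a), there is $C_0>0$ such that
$$\Big|H_0\Big(\sum m_j\gamma_j\Big)\Big|\le C_0\Big(\sum|m_j|\deg\gamma_j\Big)^2\tag{9}$$
for every combination of orbits in $N$ which bounds in $Y_{0,0}$. **Fix an integer $n\ge2C_0+1$.**

### The forms $\lambda_T$

Choose a smooth convex function $g$ on $[1,\infty)$ which equals $2(n-1)$ near $s=1$ and equals $(n-1)s$ for $s\ge3$. Attach an end $[1,\infty)\times(\mathbb R/\mathbb Z)^2$ to each boundary torus of $N$. Define
$$\hat\beta=\beta+2(n-1)\,d\theta\ \text{ on }N,\qquad\hat\beta=s\,d\varphi+g(s)\,d\theta\ \text{ on the ends}.$$
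The field $X$ extends over the ends as $\partial_\theta-g'(s)\partial_\varphi$, still spanning $\ker d\hat\beta$. The function $\hat\beta(X)$ vanishes for $s\ge3$, so $B=\max|\hat\beta(X)|$ is finite.

For $T\ge T_0:=\max(2B,4)$, cut off the ends at $s=T$ and put
$$\lambda_T=T\,d\theta+\hat\beta.$$
Then $\lambda_T\wedge d\lambda_T=(T+\hat\beta(X))\,d\theta\wedge d\hat\beta>0$. With $\varphi'=\varphi+n\theta$, we have
$$\lambda_T=s\,d\varphi'+(T-s)\,d\theta\qquad(s\ge3).$$
This is the standard form on a round three-sphere. Collapse the circles $\varphi'=\text{const}$ at $s=T$; they have class $\mu_i-n\ell_i$. We obtain a smooth contact form $\lambda_T$ on $Y_{n,n}$, supported by its open book.

For $s\ge3$ the Reeb flow is the Hopf flow, with all orbits of action $T$. We assign degree $1$ to the two binding orbits, as for the other Hopf orbits. The pages have area $2T$. Hence
$$\operatorname{vol}(\lambda_T)=2T^2+\text{const},\qquad(T-B)\deg\alpha\le\mathcal A(\alpha)\le(T+B)\deg\alpha$$
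for every orbit set $\alpha$, with the constant independent of $T$.

**Lemma 6.** $D(\lambda_T)\ge e^{-2}(T/T_0)^2D(\lambda_{T_0})$.

*Proof.* Identify the underlying manifolds by reparametrizing $s$. Use a smooth family of diffeomorphisms $[1,T_0]\to[1,T]$ which starts at the identity, fixes a neighbourhood of $1$, and is multiplication by $T/T_0$ near $T_0$.

Near the binding, $\eta_T=\lambda_T/T$ is then independent of $T$. Elsewhere, its $T$-derivative $\dot\eta_T$ is $-\hat\beta/T^2$ plus a multiple of $\iota_{\partial_s}d\hat\beta$. The latter form vanishes on the Reeb field $R_T=TX/(T+\hat\beta(X))$ of $\eta_T$. So $|\dot\eta_T(R_T)|\le2B/T^2$.

The proof of Gray's theorem [Ge, §2.2] gives an isotopy $\psi_T$ with
$$\psi_T^*\eta_T=e^{h_T}\eta_{T_0},\qquad h_{T_0}=0,\qquad\dot h_T=\dot\eta_T(R_T)\circ\psi_T.$$
Thus $|h_T|\le2B/T_0\le1$. Now apply (6). ∎

### The linking computation

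**Lemma 7.** *Fix $T$ and an orbit set $\alpha'$ of $\lambda_T$. For orbit sets $\alpha$ homologous to $\alpha'$,*
$$H(\alpha-\alpha')\ge\tfrac12(\deg\alpha)^2-O(\deg\alpha+1).$$

*Proof.* Near the binding and near $\partial N\cup S$, the flow lines are the fibres of a circle bundle. Moving orbits slightly through such fibres changes neither helicity nor degree. So we may assume that $\alpha$ and $\alpha'$ avoid these sets.

Write $z=\alpha-\alpha'=\partial Z$. Split it as $z=z_0+z_1+z_2$, with $z_0$ in $N$ and $z_i$ in the $i$th solid torus. We will use the symmetry of linking numbers: $Z\cdot\partial P=P\cdot z$ for every 2-chain $P$ whose boundary misses $z$.

*The solid tori.* Use the framing $\tau=\partial_s$. The linearized flow is a shear, so the rotation numbers vanish. Let $\ell_i(s)$ and $\mu_i(s)$ be the copies of $\ell_i$ and $\mu_i$ at level $s$. Define
$$w_i(s)=Z\cdot\ell_i(s),\qquad u_i(s)=Z\cdot\mu_i(s),\qquad f_i=u_i-g'w_i.$$
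The functions $w_i,u_i$ are step functions. Their values at $T$ will mean their values just below $T$.

Suppose that the orbits of $z_i$ at level $s$ have total degree $q$. Their total class in that torus is $q(\mu_i-g'(s)\ell_i)$. Apply symmetry to thin annuli crossing this level. It shows that $w_i$ jumps by $q$ and $u_i$ jumps by $g'(s)q$. So $f_i$ is continuous, and these orbits contribute $qf_i(s)$ to $Z\cdot z_i^\tau$. Between the jumps, $f_i'=-g''w_i$.

Near $s=T$, the curve $\mu_i-n\ell_i$ bounds a disc missing $z$. Thus $u_i(T)=nw_i(T)$, which gives $f_i(T)=w_i(T)$. Also $f_i(1)=u_i(1)$. Integrating by parts,
$$Z\cdot z_i^\tau=\int f_i\,dw_i=w_i(T)^2-u_i(1)w_i(1)+\int_1^Tg''w_i^2\,ds.$$

*The mapping torus.* The annulus $S$ misses $z$, so $u_1(1)=u_2(1)=:u$. The cycle $\ell_1(s)+\ell_2(s)$ bounds part of a page. Therefore $w_1(s)+w_2(s)$ is the degree of the part of $z$ lying in $N$ or below level $s$. In particular, $w_1(1)+w_2(1)=\deg z_0$.

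On the $i$th boundary torus, the boundary of $Z\cap N$ has class $u\ell_i-w_i(1)\mu_i$. Subtracting $u\Sigma$ leaves only multiples of the $\mu_i$, and these bound meridian discs in $Y_{0,0}$. So $(Z\cap N)-u\Sigma$ extends to a chain in $Y_{0,0}$ with boundary $z_0$. It follows that the orbits in $N$ contribute $H_0(z_0)+u\deg z_0$ to $H(z)$.

*The sum.* The terms containing $u$ cancel, leaving
$$H(z)=H_0(z_0)+w_1(T)^2+w_2(T)^2+\int_1^Tg''\,(w_1^2+w_2^2)\,ds.\tag{10}$$

Put $d=\deg\alpha$, $d'=\deg\alpha'$ and $d_0=\deg(\alpha\cap N)\le d$. Every orbit has positive degree. Hence $w_1+w_2\ge d_0-d'$ at every level, and $w_1(T)+w_2(T)=d-d'$. We also have $w_1^2+w_2^2\ge\frac12(w_1+w_2)^2$, $g''\ge0$, and $\int g''=n-1\ge2C_0$. So (9) and (10) give
$$H(z)\ge-C_0(d_0+d')^2+\tfrac12(d-d')^2+C_0\max(d_0-d',0)^2.$$
Since $d'$ is fixed, the right side is at least $\frac12d^2-O(d+1)$. ∎

### Proof of the Theorem

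Fix $T\ge T_0$. By Corollary 4, Lemma 7 and the comparison of action with degree, every homogeneous class $\sigma$ on $Y_{n,n}$ satisfies
$$I(\sigma)\ge\frac{c_\sigma(\lambda_T)^2}{2(T+B)^2}-O\big(c_\sigma(\lambda_T)+1\big).$$
The implied constant may depend on $T$, but not on $\sigma$. Letting $I(\sigma)\to\infty$ gives $V(\lambda_T)\le2(T+B)^2$.

Since $\operatorname{vol}(\lambda_T)=2T^2+\text{const}$, Lemma 6 now gives
$$e^{-2}(T/T_0)^2D(\lambda_{T_0})\le D(\lambda_T)\le4BT+C,$$
with $B$ and $C$ independent of $T$. Letting $T\to\infty$ shows that $D(\lambda_{T_0})=0$.

By (6) and Lemma 5, $D(\lambda)=0$ for every contact form $\lambda$ defining $\xi$ on $Y$. Together with the lower bound (5), this proves the Theorem. ∎
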